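\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\lec}{\lesssim}
\newcommand{\les}{\lesssim_*}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Stable blowup without symmetry\\ for the energy-critical Schr\"odinger flow}
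\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Finite-time singularities of Schr\"odinger maps on $\R^2$ have so far been found only for specially tuned equivariant data. We show that they can form from an open set of smooth data, with no symmetry assumed. The target is any compact K\"ahler manifold of complex dimension at least two containing a rigid rational curve, provided the metric is flat and the curve straight near one point of the curve. The data are arbitrarily close to an energy-minimizing harmonic map. The solutions concentrate at the universal scale $\sqrt{T-t}\,e^{-(1+o(1))\sqrt{|\log(T-t)|}}$, and the bubble makes infinitely many turns. The proof uses local decay for the linearized flow, an exact formula for the radiation, and the Hopf differential to derive two nonlocal equations for the bubble and the neck attached to it.
\end{abstract}

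\tableofcontents

\section{Introduction and main results}

Let $N$ be a compact K\"ahler manifold of complex dimension $n$. The \emph{Schr\"odinger flow} for maps from $\R^2$ to $N$ is
\begin{equation}\label{sm}
u_t=J\tau(u),\qquad u(0)=u_0,
\end{equation}
where $J$ is the complex structure and $\tau(u)=D_j\p_ju$ is the tension field. For $N=\mathbb S^2$ it reads $u_t=u\times\Delta u$. We identify $x\in\R^2$ with $z\in\C$, write $i$ for $J$, and use the Hermitian product $\langle\cdot,\cdot\rangle$ on $TN$, linear in the first entry. With $\p=\frac12(\p_1-i\p_2)$ and $\pb=\frac12(\p_1+i\p_2)$ we have $\tau(u)=4D_{\bar z}\p u=4D_z\pb u$.

The following facts form the background for our result.
\begin{itemize}
\item \textbf{Energy and scaling.} The energy $\frac12\int|\nabla u|^2$ is conserved, and is invariant under the symmetry $u\mapsto u(\la^2t,\la x)$. Holomorphic maps $\C\cup\{\infty\}\to N$ minimize it in their homotopy classes and are static solutions.

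\item \textbf{Local theory and small data.} Embed $N$ in a Euclidean space. For $o\in N$ let $H^\infty_o$ be the set of maps with $u-o\in H^k$ for all $k$. Each $u_0\in H_o^\infty$ has a unique maximal solution $u\in C([0,T);H^\infty_o)$, and if $T<\infty$ then $\|u(t)-o\|_{H^6}$ is unbounded \cite{DW,Mc}. Solutions of small energy are global \cite{BIKT,Li}.

\item \textbf{Stability of harmonic maps.} For $N=\mathbb S^2$, Gustafson, Kang and Tsai \cite{GKT} proved that equivariant harmonic maps of degree at least four are asymptotically stable in their symmetry class. Degree three was added in \cite{GNT}, and finite-time blowup near the degree two maps was excluded in \cite{BPT}.

\item \textbf{Singularities.} In degree one, equivariant blowup was constructed by Merle, Rapha\"el and Rodnianski \cite{MRR}, from a set of data of codimension one, and by Perelman \cite{P}. Further regimes, of higher codimension, appear in \cite{JXYZ}, and infinite-time bubble towers in \cite{Y}. For critical wave maps there is blowup which is stable within a symmetry class \cite{RS,RR}; see \cite{KMS} for perturbations that break the symmetry.
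\end{itemize}

The question raised in \cite{GKT} was whether \eqref{sm} forms singularities. The results above leave open whether it can do so for data that have not been tuned. We show that it can. We assume that $n\ge2$ and that $N$ contains an embedded holomorphic sphere $\Sigma$ with two properties.
\begin{itemize}
\item[(R)] The normal bundle of $\Sigma$ has no nonzero holomorphic section.
\item[(F)] Near some point $o\in\Sigma$ there are holomorphic coordinates, centred at $o$, in which the metric is Euclidean and $\Sigma$ is the axis $\C e_1$.
\end{itemize}

\begin{theorem}[Main result]\label{main}
Assume {\rm(R)} and {\rm(F)}. There are an integer $k_*$ and a holomorphic parametrization $Q$ of $\Sigma$ with $Q(\infty)=o$ such that the following holds. For every small $\e>0$ there is a nonempty set $\mathcal O_\e\subset H_o^\infty$, open in the $H^{k_*}$ topology, whose elements satisfy
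\[
\|u_0-Q\|_{L^\infty}+\|\nabla(u_0-Q)\|_{H^{k_*-1}}\lec\e,
\]
and for each $u_0\in\mathcal O_\e$:
\begin{enumerate}
\item the solution blows up at a finite time $T\lec\e^{-2}|\log\e|^4$;
\item there are $a_*\in\C$, a holomorphic parametrization $Q_*$ of $\Sigma$, and $C^1$ functions $\la(t)>0$, $\alpha(t)\in\R$ such that
\[
u\big(t,a_*+\la(t)e^{i\alpha(t)}y\big)\to Q_*(y)\quad\text{in }C^2_{\rm loc}\text{ as }t\to T;
\]
\item as $t\to T$,
\begin{equation}\label{rates}
\la(t)=\sqrt{T-t}\;e^{-(1+o(1))\sqrt{|\log(T-t)|}},\qquad
\alpha(t)=-\Big(\frac2{3\pi}+o(1)\Big)|\log(T-t)|^{3/2}.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Neither the data nor the target need have any symmetry. The constants in \eqref{rates} do not depend on $N$, $\Sigma$ or $u_0$.
\item In a complex surface, (R) says that $\Sigma\cdot\Sigma<0$. Examples are the exceptional curve of any blown-up K\"ahler surface and any smooth rational curve in a K3 surface.
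\item Metrics satisfying (F) are $C^0$-dense in every K\"ahler class. Indeed, take coordinates $w$ that straighten $\Sigma$ and in which the metric has a potential $|w|^2+O(|w|^3)$, and cut off the cubic remainder near $w=0$.
\item We expect that (F) can be dropped, but we do not prove this. The theorem does not apply to $N=\mathbb S^2$, where there is no normal direction.
\end{enumerate}
\end{remark}

We now describe the mechanism. The data are close to $Q$, but far from the origin they are displaced by $\e$ in a direction normal to $\Sigma$. By (R) the bubble cannot follow, so a neck $c\log(|x|/\la)$ forms. The energy of the neck decreases with $\la$. In a Hamiltonian system this force does not shrink the bubble directly. It makes the bubble precess, with frequency $\omega\approx|c|^2/(\la^2L)$, where $L=\log|c|^{-2}$. This frequency lies in the continuous spectrum, so the rotating tail of the bubble radiates, and the loss gives $\dot\la/\la\approx-\pi\omega/L$. Finally, $|c|$ decays more slowly than any power of $\la$, so $\la$ reaches zero in finite time.

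Several ingredients have precedents. Topping \cite{T} used a target in which bubbles prefer a particular location to produce unusual singularities of the harmonic map heat flow. Radiation damping is analysed in \cite{SW}. Nonlocal equations for the scale of a degree one bubble appear, again for the heat flow, in \cite{BHK,DPW}. Our linear estimate follows the cut-off resolvent method of Vainberg \cite{V}.

Section~\ref{s2} sets up a bootstrap argument. Section~\ref{s3} shows that the solution varies slowly near the bubble. The equations for the parameters are derived in Section~\ref{s4} and solved in Section~\ref{s5}. Theorem~\ref{main} is proved in Section~\ref{s6}. The proofs of three linear lemmas are deferred to Section~\ref{s7}.

\begin{remark}[Notation]
Multiplying the metric by a constant does not change \eqref{sm}, so we assume that the chart in (F) covers the ball of radius $3$ in $\C^n$. For $w\in\C^n$, $w^\parallel$ is the component along $e_1$ and $w^\perp=w-w^\parallel$. A dot denotes a time derivative. A prime denotes the value at an earlier time $t'$, as in $\la'=\la(t')$.
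\end{remark}

\section{The dynamics near the holomorphic spheres}\label{s2}

\subsection{Splitting the solution}

For $\beta\in\C$ with $|\beta|\le\beta_0$ small, let $Q^\beta$ be the holomorphic parametrization of $\Sigma$ determined by
\begin{equation}\label{Qb}
Q^\beta(y)=\big(\beta+y^{-1}+O(y^{-2})\big)e_1\quad(y\to\infty),\qquad \int y\,|\p Q^\beta|^2\,dy=0 .
\end{equation}
Set $Q=Q^0$. For $g=(\zeta,a,\beta)$ with $\zeta=\la e^{i\alpha}$, set $Q_g(z)=Q^\beta((z-a)/\zeta)$. Fix $R_0\ge1$ so that $Q^\beta(y)$ lies in the ball of radius $1/4$ of the chart when $|y|\ge R_0/2$. Let $B_j=\{|y|<jR_0\}$. By (R), the holomorphic sections of $(Q^\beta)^*TN$ over the sphere are spanned by $y^j\p Q^\beta$, $j=0,1,2$.

Choose holomorphic charts $p\mapsto p\ominus q\in T_qN$, depending smoothly on $q$, which vanish at $q$ and have differential the identity there. They are obtained from local charts by a partition of unity in $q$. We arrange that $p\ominus q=p-q$ when $q$ is in the unit ball of the chart. Since these charts are holomorphic, $\xi=u\ominus Q^\beta$ satisfies, for fixed $\beta$, a semilinear equation
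\begin{equation}\label{xi}
i\xi_t=\cH\xi+\cN(x,\xi,D\xi),\qquad \cH=-4D_zD_{\bar z}\ge0 .
\end{equation}
Here $\cN$ is smooth and at least quadratic in $(\xi,D\xi)$. Outside $B_{1/2}$ we have $\cH=-\Delta$ and $\cN=0$, as long as $u$ stays in the chart there.

We choose $g(t)$, by the implicit function theorem, so that in the variable $y=(z-a)/\zeta$
\begin{equation}\label{orth}
u\ominus Q_g\ \perp\ y^j\p Q^\beta\quad\text{in }L^2(B_1),\qquad j=0,1,2 .
\end{equation}

\subsection{The initial data}

Let $\rho$ be a smooth radial function with $0\le\rho\le1$, $\rho=0$ on $|x|\le1$ and $\rho=1$ on $|x|\ge2$. Define $u^\e$ by
\[
u^\e\ominus Q=\xi^\e:=\e\rho(\e x)e_2-\rho(x/R_1)(Q+\e e_2),\qquad R_1=\e^{-20}.
\]
Then $u^\e=o$ outside a compact set. We take for $\mathcal O_\e$ a very small $H^{k_*}$-neighbourhood of $u^\e$ in $H_o^\infty$. The estimates below involve a fixed finite number of derivatives, and $k_*$ is chosen larger than this number.

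The Fourier transform of $\xi^\e$ is a measure of mass $O(\e)$. For derivatives of the second term of $\xi^\e$ the mass is $O(\e^{20})$. By non-stationary phase, $e^{it\Delta}\xi^\e$ and its derivatives are $O(\e^{20})$ on $[0,1]\times B_7$. Let $\chi_0\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. Then $(1-\chi_0)e^{it\Delta}\xi^\e$ solves \eqref{xi} on $[0,1]$ up to a compactly supported error $O(\e^{20})$. The local smoothing estimate \eqref{ls} and a continuity argument show that $T>1$ and that
\[
u\ominus Q=(1-\chi_0)e^{it\Delta}\xi^\e+O(\e^{10})\quad\text{on }[0,1]
\]
in high Sobolev norms.

It is convenient to give the solution a static past. Let $\vartheta_0(t)$ be smooth, with $\vartheta_0=0$ for $t\le0$ and $\vartheta_0=1$ for $t\ge1$. For $t\le1$ we replace $u\ominus Q$ by $\vartheta_0(u\ominus Q)$, keeping the name $u$. Thus $u=Q$ for $t\le0$, equation \eqref{sm} holds for $t\ge1$, and on $[0,1]\times B_7$ it holds up to $O(\e^{10})$. This last error is smaller than all the others in what follows.

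\subsection{A formula for the radiation}

Let $\Pi:N\to\C^n$ be a smooth map that agrees with the chart on the ball of radius $2$. Put
\[
U=\Pi(u),\qquad F=(i\p_t+\Delta)U,\qquad c(t)=\frac1{2\pi}\int F(t,x)\,dx\in\C^n,
\]
where for $t\le1$ we multiply $F$ by $\chi_0$. The source $F$ vanishes wherever $u$ lies in the ball of radius $2$. The vector $c$ is the slope of the neck.

Let $E(x)=\frac1{2\pi}\log|x|$, so that $\Pi(Q_g)=\beta e_1+E*\Delta\Pi(Q_g)$. The forward fundamental solution of $i\p_t+\Delta$ is $G_s(x)=-(4\pi s)^{-1}e^{i|x|^2/4s}$. Its primitive is
\begin{equation}\label{Es}
E_s:=\int_0^sG_{r}\,dr=E-\frac{\log s+\kappa}{4\pi}+k_s,\qquad
k_s(x)=\frac1{4\pi}\int_0^{|x|^2/4s}\frac{e^{ir}-1}{r}\,dr ,
\end{equation}
where $\kappa$ is a constant with $\Im\kappa=\pi/2$. We have $\Delta k_s=-iG_s$, $|E_s|\lec\log(2+s/|x|^2)$, and
\begin{equation}\label{ks}
|k_s|\lec\log\Big(1+\frac{|x|^2}s\Big),\qquad |\nabla k_s|\lec\min\Big(\frac1{\sqrt s},\frac{|x|}s\Big),\qquad|\p_sk_s|\lec\frac{|x|^2}{s^2}.
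\end{equation}
Define $V$ by Duhamel's formula,
\begin{equation}\label{duh}
U(t)=V(t)+\Pi(Q)+\int_0^\infty E_s*F_t(t-s)\,ds .
\end{equation}
By \eqref{Es}, this can be written as
\begin{equation}\label{rep}
U=V+E*F-\frac12\int_0^\infty(\log s+\kappa)\,\dot c(t-s)\,ds+Z,\qquad Z(t)=\int_0^\infty k_s*F_t(t-s)\,ds .
\end{equation}
The function $V$ is a free wave for $t\ge1$. The description of $u$ on $[0,1]$ gives $V=\vartheta_0e^{it\Delta}\xi^\e+O(\e^{10})$ for all $t$, together with derivatives. Set
\[
v(t)=\vartheta_0(t)\,e^{it\Delta}[\e\rho(\e\,\cdot)e_2](0).
\]
Then
\begin{gather}
|\p_t^j\nabla^lV|\lec\e^{1+2j+l}+\e^{10},\qquad |\nabla V^\parallel|+|\p_t(V(t,0)-v)|\lec\e^{10},\label{V}\\
|v|\le C_0\e,\qquad|\dot v|\lec\e^3,\qquad|v-\e e_2|\lec(\e t)^{-1}\quad(t\ge1).\label{v}
\end{gather}

\subsection{The bootstrap hypotheses}

Our small parameter is essentially $|c|$. Put $\ga_0=2\e/\log\e^{-2}$ and $t_1=\ga_0^{-2}$. Let $\ga(t)=\ga_0$ for $t\le0$, and
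\[
\ga(t)=(1-\rho(t/t_1))\ga_0+\rho(t/t_1)|c(t)|\quad(t\ge0),\qquad L=\log\ga^{-2},\qquad L_0=\log\ga_0^{-2}.
\]

The \emph{frame of $t$} is obtained by translating, rotating and parabolically rescaling so that $t$ becomes $0$ and $g(t)$ becomes $(1,0,\beta)$. In this frame, $\xi$ denotes $u\ominus Q^\beta$ at all times, with $\beta=\beta(t)$ frozen. Formula \eqref{rep} holds in every frame. For an integer $m\ge10$, fixed in Section~\ref{s3}, let
\[
\tn{w}_{B}=\|w\|_{H^m((-1,0)\times B)}+\|\nabla w\|_{H^m((-1,0)\times B)} .
\]

Let $\de>0$ be small and $C_1=C_0+2$. Until Section~\ref{s6} we assume that the following hold for all $t\le T_1$, where $T_1<T$.
\begin{itemize}
\item[(H1)] $|\beta|\le\beta_0$, and $u(t,x)$ lies in the closed unit ball of the chart for $|x-a|\ge R_0\la/2$.
\item[(H2)] In the frame of $t$, $\|\xi(0)\|_{H^{m+1}(B_4)}\le\ga^{1-\de}$ and $\tn{u_t}_{B_4}\le\ga^{2-\de}$.
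\item[(H3)] $|c|\le C_1\ga$ and $\la|\dot\zeta|\le C_1^2\ga^2/L$.
\item[(H4)] For $t'\le t$ we have $\la\le2\la'$ and $\frac12(\la/\la')^\de\ga'\le\ga\le2\ga'$. If also $t'\ge0$, then $t-t'\le\la'^2\ga'^{-2}L'^3$.
\end{itemize}
They hold strictly for $T_1=1$.

We write $A\les B$, or $A=O_*(B)$, if $|A|\lec\ga^{-C\de}B$ with $C$ independent of $\de$. The letter $\theta$ denotes a positive number independent of $\de$, which may decrease from line to line. We choose $\de$ much smaller than all values of $\theta$, and then $\e$ small. From now on $o(1)$ denotes a quantity bounded by a constant times a negative power of $L$.

Taking $t'=0$ in (H4) gives $\la\le2$, $\ga\le2\ga_0$ and $\e\lec L\ga\la^{-\de}$. By \eqref{V}, in the frame of $t$,
\begin{equation}\label{V2}
|\nabla V|\les\ga^2,\qquad|\nabla V^\parallel|+|\p_t^j\nabla^lV|\les\ga^3\quad(j\ge1).
\end{equation}
Also by (H4), $\ga$ is comparable to a single number $\ga_\Lambda$ on the set of times $t\geq0$ at which $\la\in[\Lambda,2\Lambda]$, and
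\begin{equation}\label{stay}
\text{this set has diameter }\lec\Lambda^2\ga_\Lambda^{-2}|\log\ga_\Lambda|^3.
\end{equation}

Next consider, in the frame of $t$, an earlier time $t'$ at lag $s$. We need only those $t'$ that come after the original time $0$, since $F_t=0$ before. By (H3) and (H4), $|\p_s\la'^2|\lec\min(1,\ga^2L^{-1}\la'^{3\de})$. Hence
\begin{equation}\label{past1}
\tfrac12\le\la'\lec\min\big((1+s)^{1/2},(1+\ga^2s/L)^{2/3}\big),\qquad s\les\ga^{-2}\la'^2,\qquad \ga'\lec\ga(1+\ga^2s)^\de .
\end{equation}
In particular $\int\la'^{-1/2}(1+s)^{-1}ds\lec L$. By (H2) we have $\la|\dot a|\lec\ga^{2-\de}$ at every time, so \eqref{stay} gives $|a'|\les\la'$. Therefore
\begin{equation}\label{past2}
\operatorname{supp}F(t')\subset\{|x|\les\la'\},\qquad\|F_t(t')\|_{L^1}\les\ga^2\la'^{-2+2\de}.
\end{equation}

The memory of the radiation enters through the operator
\[
\cK[w](t)=\int_0^\infty\frac{w(t-s)}{s+\la(t)^2}\,ds .
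\]

\begin{lemma}\label{ext}
In the frame of $t$, at time $0$ and for $|x|\le R$ with $R\ge1$, we have:
\begin{enumerate}
\item[(i)] $U=V+E*F+Z-\frac12(\cK[c]+\kappa c)+O_*(\ga^2)$, where the error is independent of $x$, and $|\nabla Z|\les R\ga^2$.
\item[(ii)] Let $1\le p\le3$, and suppose $\|F_{tt}\|_{L^2}\lec\ga^p$ at every time up to $t$, in the frame of that time. Then
\[
U_t=E*F_t-\tfrac12(\cK[\dot c]+\kappa\dot c)+O_*(R^2\ga^p)\quad\text{in }C^1 .
\]
In particular $\|u_t\|_{H^1(B_7)}\les\ga^2$.
\end{enumerate}
In the original variables we also have:
\begin{enumerate}
\item[(iii)] If $0\le t'\le t$ and $\la\ge\ga'\la'$, then $(V+Z)(t,a(t))-v(t)$ differs from its value at $t'$ by $O_*(\ga'^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \eqref{rep}, replace $\log s$ by $\log(1+s)$, at a cost $O_*(\ga^2)$, and integrate by parts. By \eqref{ks} and \eqref{past2},
\[
|\nabla Z|\les\ga^2\int\frac{R+\la'}{s+\sqrt s}\,\la'^{-2+2\de}\,ds\les R\ga^2 .
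\]
This proves (i). For (ii), differentiate \eqref{rep} in time and argue in the same way, using \eqref{V2} and $\|F_{tt}(t')\|_{L^1}\lec\ga^p\la'^{-4+3\de}$. By (H2) we may always take $p=2-\de$.

For (iii) we use the frame of $t'$, in which $t-t'\les\ga'^{-2}$ and $|a-a'|\les1$. By \eqref{V}, $|\nabla V|\les\ga'^2$ and $|\p_t(V(\cdot,a')-v)|\les\ga'^4$. This deals with $V-v$.

For $Z$, let $\la''$ be the scale at the time of a source. Sources between $t'$ and $t$ have $\la''\ge\la/2$, and $r\mapsto r^{-1}\log(1+r/s)$ is decreasing. So their contribution is
\[
\les\ga'^2\int_0^{t-t'}\la^{-2}\log(1+\la^2/s)\,ds\les\ga'^2 .
\]
For a source at lag $s$ before $t'$, the two kernels differ on its support by
\[
\les\min\Big(\log\Big(1+\frac{\la''^2}s\Big),\frac{\la''^2}{\ga'^2s^2}\Big)+\frac{\la''}{s+\sqrt s}.
\]
Multiplying by $\ga'^2\la''^{-2+2\de}$ and integrating with the help of \eqref{past1} gives $O_*(\ga'^2)$.
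\end{proof}

\section{Local decay and slow variation}\label{s3}

The operator $\cH$ has an eigenvalue and resonances at zero, so $e^{-it\cH}$ does not decay locally. Its high time derivatives do.

\begin{lemma}\label{decay}
There is an integer $A\ge9$ such that the following holds uniformly in $|\beta|\le\beta_0$. Suppose $(i\p_t-\cH)w=f$, where $f(t)$ is supported in $B_3$, $w\in C_tL^2$, and both vanish for $t\ll0$. Then
\[
\|\p_t^Aw\|_{L^2((-1,0);H^1(B_6))}\lec\|f\|_{H^A((-3,0);L^2)}+\int_{-\infty}^0\langle t\rangle^{-4}\|f(t)\|_{L^2}\,dt .
\]
\end{lemma}

The proof is in Section~\ref{s7}. We fix $m=A+1$.

\begin{proposition}\label{slow}
In the frame of $t$, at time $0$,
\begin{equation}\label{slow1}
\|\xi_{tt}\|_{H^1(B_6)}+\|F_{tt}\|_{L^2}+|\ddot c|+|\ddot\zeta|\lec\ga^{2+\theta}.
\end{equation}
Moreover
\begin{equation}\label{slow2}
\tn{\xi_t}_{B_j}\lec\|\xi_t(0)\|_{H^1(B_{j+1})}+\ga^{2+\theta},\qquad j=4,5 .
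\end{equation}
\end{proposition}

\begin{proof}
We work in this frame on the time interval $[-2h,0]$, where $h=1/\ga$. There $g$ changes by $O_*(\ga)$. By (H2), on each unit time interval over $B_3$, the $H^m$ norm of $(\xi,D\xi)$ is $O_*(\ga)$ and that of $(\xi_t,D\xi_t)$ is $O_*(\ga^2)$. Since $H^m$ is an algebra,
\begin{equation}\label{Nt}
\|\p_t\cN\|_{H^m}\les\ga^3\quad\text{on each such interval.}
\end{equation}

Let $\vartheta(t)$ be a cutoff on the scale $h$, equal to $0$ for $t\le-2h$ and to $1$ for $t\ge-h$. Split $U_{tt}=W+W_1$, where
\[
W(t)=\int_0^\infty G_s*(\vartheta F_{tt})(t-s)\,ds,\qquad W_1(t)=V_{tt}+\int_0^\infty G_s*((1-\vartheta)F_{tt})(t-s)\,ds .
\]
By unitarity, $\|W\|_{H^1}\les h\ga^2=\ga$. For $t\ge-h/2$, the integral in $W_1$ involves only $s\ge h/2$. If $x\in B_6$ and $y$ is in the support of the source, then $|x-y|^2\les s$ by \eqref{past1} and \eqref{past2}. One integration by parts in $s$, together with \eqref{V2}, shows that $W_1$ and its derivatives are $O_*(\ga^2/h)=O_*(\ga^3)$ on $[-h/2,0]\times B_6$.

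Take $\chi\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, and set $w=\vartheta\chi\xi_{tt}+(1-\chi)W$. Then $w=0$ for $t\le-2h$, and
\[
(i\p_t-\cH)w=\vartheta\chi\,\p_t^2\cN+i\dot\vartheta\chi\xi_{tt}+[\Delta,\chi](\vartheta\xi_{tt}-W).
\]
The right side is supported in $B_3$ and is $O_*(\ga)$ in $L^2$ at all times. For $t\ge-h/2$ it equals $\chi\p_t^2\cN+[\Delta,\chi]W_1$. By \eqref{Nt}, it is then $O_*(\ga^3)$ in $H^A_tL^2$ on unit intervals. Also $\xi_{tt}=w+(1-\chi)W_1$ for these $t$. Lemma~\ref{decay} gives
\[
\|\p_t^m\xi_t\|_{L^2(I;H^1(B_6))}\les\ga^3
\]
for every unit interval $I\subset[-h/4,0]$.

On the other hand $\|\xi_t\|_{H^1(B_6)}\les\ga^2$ by Lemma~\ref{ext}(ii). Interpolating on time intervals of length $\ga^{-1/m}$, we obtain
\[
\sup_{[-1,0]}\|\p_t^j\xi_t\|_{H^1(B_6)}\les\ga^{2+j/m},\qquad 1\le j<m .
\]
Spatial derivatives are recovered from $\cH\p_t^j\xi_t=i\p_t^{j+1}\xi_t-\p_t^{j+1}\cN$ by interior elliptic estimates, descending in $j$ and using \eqref{Nt}. This gives \eqref{slow2} and the bounds on $F_{tt}$ and $\ddot c$. The bound on $\ddot\zeta$ follows by differentiating \eqref{orth} twice.
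\end{proof}

\section{The parameter equations}\label{s4}

We need two more lemmas from Section~\ref{s7}. The first is a quantitative form of (R).

\begin{lemma}\label{static}
Let $\xi$ be an $H^2$ section of $(Q^\beta)^*TN$ over $B_5$. Suppose that $\xi=d+E*f+r$ on $B_5\setminus B_2$, where $d\in\C^n$ and $f\in L^2$ is supported in $\overline{B_1}$. Put $c=\frac1{2\pi}\int f$ and $\eta=\|\cH\xi\|_{L^2(B_5)}+\|r\|_{H^1(B_5\setminus B_2)}$. Then $|c^\parallel|\lec\eta$, and there is a holomorphic section $S$ with
\[
\|\xi-S\|_{H^1(B_5)}+|d-S(\infty)|\lec|c|+\eta .
\]
In particular $|d^\perp|\lec|c|+\eta$.
\end{lemma}

The second says that, on slowly varying functions, $\cK$ can be inverted by dividing by a logarithm.

\begin{lemma}\label{inv}
Let $10\le\mu\le h$. Suppose $|w|\lec M$ and $|\dot w|\lec M/\mu^2$ on $[-2h,0]$, and
\[
\int_0^h\frac{w(t-s)}{1+s}\,ds=q(t)+O(M)\quad\text{for }t\in[-h,0].
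\]
Then
\[
\Big|w(0)-\frac{q(0)}{\log h}\Big|\lec\frac M{\log\mu}+\frac1{\log^2\mu}\int_\mu^h\sup_{[-\nu,0]}|q-q(0)|\,\frac{d\nu}\nu .
\]
\end{lemma}

We always apply this in the frame of $t$, with $\mu$ a small negative power of $\ga$, so that $\log\mu\approx L$. On the interval in question $\la\approx1$, and replacing $s+\la^2$ by $1+s$ in $\cK[w]$ costs $O(|\log\la|\sup|w|)$.

\subsection{The neck}

Put $f=\p_t\Pi(Q_{g(t)})$. Away from the bubble, $f=(\dot\beta+\dot\zeta z^{-1}+O(z^{-2}))e_1$ is holomorphic. So $\pb f$ has compact support, and
\begin{equation}\label{f}
\int\pb f\,dx=\pi\dot\zeta e_1,\qquad\|\pb f\|_{L^1}\lec\ga^{2-\de}/\la .
\end{equation}

\begin{proposition}\label{neck}
In the frame of $t$, at time $0$,
\begin{gather}
\|\xi\|_{H^1(B_5)}\lec\ga,\qquad|c^\parallel|\les\ga^2,\label{n1}\\
|\dot c|+|\dot\beta|+\|\xi_t-\p_tQ_g\|_{H^1(B_5)}+\|F_t-\Delta f\|_{L^2}\lec\ga^{2+\theta}.\label{n2}
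\end{gather}
In the original variables, if $0\le t'\le t$ and $\la\ge\ga'\la'$, then
\begin{equation}\label{ceq}
\cK[c^\perp](t)-\cK[c^\perp](t')=2\big(v(t)-v(t')\big)+O(\ga').
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{xi}, $\cH\xi=O_*(\ga^2)$ in $L^2(B_5)$. By Lemma~\ref{ext}(i), we can apply Lemma~\ref{static} to $\xi$ with source $F-\Delta\Pi(Q^\beta)$, with $\eta\les\ga^2$, and with
\[
d=(V+Z)(0,0)-\tfrac12(\cK[c]+\kappa c)-\beta e_1 .
\]
The conditions \eqref{orth} force $S=O(\ga)$, and \eqref{n1} follows. The bound $d^\perp=O(\ga)$, used at $t$ and at $t'$, together with Lemma~\ref{ext}(iii), gives \eqref{ceq}.

Next apply Lemma~\ref{static} to $\xi_t$. By \eqref{slow1} and Lemma~\ref{ext}(ii) we may take the source $F_t$, $d=-\frac12(\cK[\dot c]+\kappa\dot c)$ and $\eta\lec\ga^{2+\theta}$. Hence
\[
|\dot c^\parallel|\lec\ga^{2+\theta},\qquad\cK[\dot c^\perp]=O(|\dot c|+\ga^{2+\theta}).
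\]
Let $P=\sup_{t\le T_1}\la^2|\dot c|\ga^{-2-\theta/2}$, which is finite. We use Lemma~\ref{inv} with $w=\dot c^\perp$, $q=0$, $h=\ga^{-2}$, $\mu=\ga^{-\theta/4}$ and $M=(P+1)\ga^{2+\theta/2}$. The part $s\ge h$ of $\cK[\dot c^\perp]$ is $O(\ga/h)$, by an integration by parts and \eqref{past1}. We find $P\lec1+(P+1)/L_0$, so $P\lec1$.

After decreasing $\theta$, we have shown that $\dot c$ and $d$ are $O(\ga^{2+\theta})$. Therefore so are $\xi_t-S$ and $S(\infty)$. Differentiating \eqref{orth} shows that $S=\p_tQ_g+O(\ga^{2+\theta})$, which bounds $\dot\beta$ and $\xi_t-\p_tQ_g$. By elliptic regularity the latter bound also holds in $H^2(B_4)$. With \eqref{slow1} this gives the bound on $F_t-\Delta f$.
\end{proof}

\subsection{The bubble}

\begin{proposition}\label{bubble}
There is a bounded real function $\kappa_\beta$ of $\beta$ such that
\begin{equation}\label{zeq}
\bar\zeta\big(\cK[\dot\zeta]+(\kappa+\kappa_\beta)\dot\zeta\big)=-i|c|^2+O(\ga^{2+\theta}),\qquad\la|\dot a|\lec\ga^{2+\theta}.
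\end{equation}
\end{proposition}

\begin{proof}
For $t\le1$ all terms are $O(\e^{10})$. For $t\ge1$ we work in the frame of $t$. Fix a value of $\theta$ for which \eqref{slow1} and \eqref{n2} hold, and set $R=\ga^{-\theta/10}$ and $\mu=R^3$. We call a quantity \emph{negligible} if it is $O_*(\ga^2/R)$.

By \eqref{sm}, the Hopf differential $\Phi=\langle\p u,\pb u\rangle$ satisfies $\pb\Phi=\frac i4(\langle\p u,u_t\rangle-\langle u_t,\pb u\rangle)$. Writing $\operatorname{av}$ for the average over $|z|=R$, we get
\begin{equation}\label{hopf}
\pi\operatorname{av}(z^{j+1}\Phi)=\frac i4\int_{|z|<R}z^j\big(\langle\p u,u_t\rangle-\langle u_t,\pb u\rangle\big)\,dx,\qquad j=0,1 .
\end{equation}

\textbf{Step 1: the interior.} By Lemma~\ref{ext} and Proposition~\ref{neck}, on $|z|\le R$ we have
\[
u_t=-(\dot\zeta z+\dot a)\p Q^\beta+O_*(R^2\ga^{2+\theta}),\qquad\nabla u=\nabla Q^\beta+O_*(\ga),
\]
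in $L^2$ on unit discs. By \eqref{Qb},
\[
\int_{|z|<R}z|\p Q^\beta|^2=O(R^{-1}),\qquad\int_{|z|<R}|z|^2|\p Q^\beta|^2=\pi(\log R^2+\kappa_\beta)+O(R^{-1}),
\]
which defines $\kappa_\beta$. Up to negligible terms, the right side of \eqref{hopf} is therefore
\begin{equation}\label{inner}
-\frac i4\,\bar{\dot a}\,\|\p Q^\beta\|_{L^2}^2\quad(j=0),\qquad-\frac{i\pi}4(\log R^2+\kappa_\beta)\,\bar{\dot\zeta}\quad(j=1).
\end{equation}

\textbf{Step 2: the radiation on the circle.} We claim that on $|z|=R$, up to a negligible error,
\begin{equation}\label{b}
\pb Z=be_1,\qquad b:=\frac i4\big(\cK[\dot\zeta]+(\kappa-\log R^2)\dot\zeta\big).
\end{equation}
In $\pb Z=\int\pb k_s*F_t(-s)\,ds$, replace $F_t(-s)$ by $\Delta f(-s)$ for $s\ge\mu$ and by $\Delta f(0)$ for $s\le\mu$. By \eqref{n2} and \eqref{slow1}, this costs $O_*((R+\mu^2)\ga^{2+\theta})$, which is negligible. Now
\[
\pb k_s*\Delta f=\Delta k_s*\pb f=-iG_s*\pb f .
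\]
For $s\ge\mu$ we use $-iG_s(z)=\frac i{4\pi s}+O(|z|^2/s^2)$ and \eqref{f}. The result is $\frac i4e_1\int_\mu^\infty\dot\zeta(-s)\,ds/s$, with error
\[
\les\ga^2\int_\mu^\infty(R+\la')^2\la'^{-1+2\de}s^{-2}\,ds\les\ga^2R^2/\mu
\]
by \eqref{past1}. The range $s\le\mu$ gives $-iE_\mu*\pb f(0)$. By \eqref{Es} this equals $\frac i4(\log\mu-\log R^2+\kappa)\dot\zeta e_1$ up to a negligible error. Finally, by the bound on $\ddot\zeta$, the expression $\dot\zeta(0)\log\mu+\int_\mu^\infty\dot\zeta(-s)\,ds/s$ differs negligibly from $\cK[\dot\zeta]$. This proves \eqref{b}.

\textbf{Step 3: the boundary term.} Near the circle, $\nabla u=\nabla Y+\nabla(V+Z)$, where $Y=E*F$ is harmonic outside $B_1$. There $\langle\p Y,\pb Y\rangle$ is holomorphic, with expansion $|c|^2/(4z^2)+O(z^{-3})$ at infinity. So it contributes exactly $0$ to $\operatorname{av}(z\Phi)$ and exactly $|c|^2/4$ to $\operatorname{av}(z^2\Phi)$. On the circle,
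\[
z^2\p Y=-(1+O(R^{-1}))e_1+O_*(R\ga),\qquad\pb Y=O_*(\ga/R),\qquad\nabla(V+Z)=O_*(R\ga^2).
\]
With \eqref{V2} and \eqref{b}, the remaining part of $z^2\Phi$ equals $-\bar b$ up to a negligible error. Note that $b=O_*(\ga^2)$.

Compare with \eqref{inner}. The case $j=0$ shows that $\dot a$ is negligible. The case $j=1$, after conjugation, gives $\frac14|c|^2-b=\frac i4(\log R^2+\kappa_\beta)\dot\zeta$ up to a negligible error. This is \eqref{zeq}.
\end{proof}

\section{Solution of the parameter equations}\label{s5}

For $0\le t'\le t$ we write $\ell=\log(\la'^2/\la^2)$. By (H4), $\ell\ge-2$.

\begin{proposition}\label{ode}
Let $t_2=\ga_0^{-2}L_0^{5/4}$. Then $|c|\le(C_0+1)\ga$, and
\begin{align}
\bar\zeta\dot\zeta&=-i|c|^2/L+O(\ga^2L^{-3/2})&&(t\ge0),\label{o1}\\
\frac d{dt}\la^2&=-(2\pi+o(1))\,\ga^2/L^2&&(t\ge t_2),\label{o2}\\
L^2-L'^2&=(4+o(1))\,\ell+O(L^{1/2})&&(0\le t'\le t).\label{o3}
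\end{align}
In \eqref{o3} the $o(1)$ refers to $L'$. On $[0,t_2]$ we have $\la=1+o(1)$.
\end{proposition}

\begin{proof}
Put $\sigma=\la^2/\ga^2$. We first record two bounds on $v$. By \eqref{v} and $\e\lec L\ga\la^{-\de}$,
\begin{equation}\label{v1}
|v(t)-v(t')|\lec\e\big(\e^2(t-t')\big)^{1/8}\lec L^{5/4}\ga\,\big((t-t')/\sigma\big)^{1/8}.
\end{equation}
If $t'\ge t_1$, the same difference is bounded both by $(\e t_1)^{-1}\lec\ga_0/L_0$ and by $\e^3(t-t')\lec\ga_0L_0^6\la'$. Hence
\begin{equation}\label{v2}
|v(t)-v(t')|\lec\ga_0\la'^{1/7}\lec\ga'\qquad(t'\ge t_1).
\end{equation}

\textbf{Step 1: variation of $c$.} Define
\[
D(t)=\cK[c^\perp](t)-\int_0^\infty\frac{c^\perp(t-s)}{s+\sigma(t)}\,ds .
\]
In the frame of $t$, take $h=\ga^{-2}$. By \eqref{ceq} and the bound on $\ga'$ in \eqref{past1},
\[
\int_0^h\frac{c^\perp(r-s)}{1+s}\,ds=D(0)+2(v(r)-v(0))+O(\ga),\qquad r\in[-h,0].
\]
Lemma~\ref{inv} with $M=\ga$, together with \eqref{v1} and \eqref{n1}, yields $Lc=D+O(L^{1/4}\ga)$.

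Return to the original variables and let $\ell\le2\sqrt{L'}$. We have
\begin{equation}\label{off}
\sigma'\lec t-t'+\sigma\lec\sigma'L'^3 .
\end{equation}
The upper bound follows from (H4). For the lower bound, either $\la\ge\la'/2$, so that $\sigma\approx\sigma'$, or (H3) gives $t-t'\gtrsim\sigma'$. By \eqref{off} and \eqref{past1}, the times before $t'$ contribute $O(L^{3\de}\ga')$ to the difference of the integrals in $D(t)$ and $D(t')$. Using \eqref{ceq} again, we obtain
\begin{equation}\label{key}
Lc(t)-L'c(t')=2\big(v(t)-v(t')\big)-\int_{t'}^t\frac{c(r)\,dr}{t-r+\sigma}+O(L^{1/4}\ga').
\end{equation}
Also by \eqref{off},
\begin{equation}\label{mass}
\int_{t'}^t\frac{dr}{t-r+\sigma}=\ell+L'-L+O(\log L),
\end{equation}
and $|L-L'|\lec1+|\ell|$ by (H4). Consequently
\begin{equation}\label{osc}
c(t)-c(t')=\frac2L\big(v(t)-v(t')\big)+O\big(\ga'(L^{-3/4}+|\ell|/L)\big).
\end{equation}

On $[0,2t_1]$ we have $\la=1+o(1)$ by (H3), and \eqref{osc} with $t'=0$ gives $c=\ga_0v/\e+O(\ga_0L^{-3/4})$. Hence $\ga=\ga_0(1+O(L^{-3/4}))$ and $|c|\le(C_0+1)\ga$ there. For $t\ge2t_1$ we have $|c|=\ga$.

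\textbf{Step 2: precession.} In the frame of $t$, apply Lemma~\ref{inv} to \eqref{zeq} with
\[
w=\dot\zeta,\qquad q=-i|c|^2/\bar\zeta,\qquad h=L/\ga^2,\qquad M=\ga^2/L .
\]
By \eqref{past1} and an integration by parts, the part $s\ge h$ of $\cK[\dot\zeta]$ is $O(1/h)=O(M)$. By \eqref{osc}, \eqref{v1} and (H3),
\[
\sup_{[-\nu,0]}|q-q(0)|\lec\ga^2\big(L^{1/4}(\ga^2\nu)^{1/8}+L^{-3/4}+\nu/h\big).
\]
The integral of this against $d\nu/\nu$ over $[\mu,h]$ is $O(\ga^2L^{3/8})$. Since $\log h=L+\log L$, we get \eqref{o1}. The real part of \eqref{o1} shows that $\la=1+o(1)$ on $[0,t_2]$.

\textbf{Step 3: radiation damping.} Let $t\ge t_2$. In the frame of $t$, put $\omega=\ga^2/L$ and $h=L^{1/8}/\omega$. By (H4), the interval $[-2h,0]$ lies after the original time $2t_1$. On this interval, \eqref{o1}, \eqref{osc} and \eqref{v2} give
\[
\la=1+O(L^{-3/8}),\qquad\bar\zeta\dot\zeta=-i\omega\big(1+O(L^{-1/2})\big).
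\]
Let $w=\Re(\bar\zeta\dot\zeta)=\la\dot\la$, so that $w=o(1)\omega$. For $r\in[-h,0]$ and $0\le s\le h$ we have $\zeta(r)/\zeta(r-s)=e^{-i\omega s}+O(\omega sL^{-3/8})$. Therefore
\[
\Re\big(\bar\zeta(r)\dot\zeta(r-s)\big)=w(r-s)+\omega\sin\omega s+O(\omega^2sL^{-3/8}).
\]

Now take the real part of \eqref{zeq} at time $r$. The term $-i|c|^2$ drops out. By \eqref{past1} and an integration by parts, the part $s\ge h$ of $\cK[\dot\zeta]$ is $O(\omega(\omega h)^{-1/3})=o(1)\omega$. Moreover
\[
\int_0^h\frac{\sin\omega s}{1+s}\,ds=\frac\pi2+o(1),\qquad\Re\big((\kappa+\kappa_\beta)\bar\zeta\dot\zeta\big)=\Big(\frac\pi2+o(1)\Big)\omega ,
\]
because $\Im\kappa=\pi/2$ and $\kappa_\beta$ is real. We conclude that
\[
\int_0^h\frac{w(r-s)}{1+s}\,ds=-(\pi+o(1))\,\omega,\qquad r\in[-h,0].
\]
Lemma~\ref{inv} with $M=o(1)\omega$ gives $w(0)=-(\pi+o(1))\omega/L$. This is \eqref{o2}.

\textbf{Step 4: decay of the neck.} Let $t'\ge2t_1$ and $\ell\le\sqrt{L'}$. By \eqref{osc} and \eqref{v2}, $c=c(t')+O(\ga'L^{-1/2})$ on $[t',t]$, so $|L-L'|\lec L^{-1/2}$. If $\ell=\sqrt{L'}$, then \eqref{key} and \eqref{mass} give
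\[
L\big(c(t)-c(t')\big)=-\ell\,c(t')+o(1)\ell\ga' .
\]
Thus $L-L'=(2+o(1))\ell/L$, and $L^2-L'^2=(4+o(1))\ell$.

For general $t'\le t$, we cut $[\max(t',2t_1),t]$ into intervals of this kind and one shorter interval. Summing, and using Step 1 on $[0,2t_1]$, we obtain \eqref{o3}.
\end{proof}

\section{Proof of the main theorem}\label{s6}

We first show that each bootstrap hypothesis holds with room to spare.

For (H3), this follows from $|c|\le(C_0+1)\ga$ and \eqref{o1}.

For (H4), Proposition~\ref{ode} gives $\la\le(1+o(1))\la'$ and
\[
-o(1)\le L-L'\le o(1)(1+|\ell|).
\]
These improve the bounds on $\la$ and $\ga$. Integrating \eqref{o2} with the lower bound on $\ga$ gives
\begin{equation}\label{life}
t-t'\lec\la'^2\ga'^{-2}L'^2 .
\end{equation}

For (H2), estimates \eqref{n2}, \eqref{zeq} and \eqref{o1} give $\|\xi_t(0)\|_{H^1(B_5)}\lec\ga^2$. Hence $\tn{u_t}_{B_4}\lec\ga^2$ by \eqref{slow2}. Also by \eqref{slow2}, $\cH\xi=i\xi_t-\cN$ is $O_*(\ga^2)$ in $H^{m-1}(B_5)$ at time $0$. With \eqref{n1} this gives $\|\xi(0)\|_{H^{m+1}(B_4)}\lec\ga$.

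For (H1), formulas \eqref{Es} and \eqref{duh} give
\[
U-\Pi(Q_g)=V-\beta e_1+\int_0^\infty E_s*(F_t-\Delta f)(t-s)\,ds+4\int_0^\infty\p k_s*\pb f(t-s)\,ds .
\]
Put $t'=t-s$. By \eqref{n2}, \eqref{f} and (H4), the two integrands are bounded, uniformly in $x$, by constants times
\[
\ga'^{2+\theta}L'\la'^{-2}\qquad\text{and}\qquad s^{-1/2}\ga'^{2-\de}\la'^{-1}.
\]
The first of these also bounds $|\dot\beta(t')|$. By \eqref{stay}, the times with $\la'\approx2^{-j}$ contribute $O(\ga_{2^{-j}}^{\theta/2})$. By \eqref{o3}, $L'^2\ge\frac12L_0^2+j$ at those times. Therefore
\[
|\beta|+\|U-\Pi(Q_g)\|_{L^\infty}\lec\e+\sum_{j\ge0}\exp\Big(-\frac\theta4\sqrt{\tfrac12L_0^2+j}\Big).
\]
The right side tends to zero with $\e$, which improves (H1). The same computation shows that $\dot\beta$ is integrable.

By continuity, (H1)--(H4) hold for all $t<T$. Taking $t'=0$ in \eqref{life} gives $T\lec\ga_0^{-2}L_0^2\approx\e^{-2}|\log\e|^4$. This is the first assertion.

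Suppose that $\la$ stayed bounded below. Then (H2) would bound $F$ in $H^6$, and Duhamel's formula would bound $U$ in $H^6$ on $[1,T)$. With (H1) and (H2) this would bound $u-o$ in $H^6$, which is impossible. So $\la\to0$, by the monotonicity in \eqref{o2}. By \eqref{o3},
\begin{equation}\label{Lrate}
L=(2+o(1))\sqrt{\log\la^{-2}}\quad\text{as }t\to T,
\end{equation}
where $o(1)$ now has its usual meaning. In particular $\ga\to0$. The parameter $\beta$ has a limit $\beta_*$. By \eqref{zeq} and \eqref{stay}, $a$ has a limit $a_*$ with $a-a_*=o(\la)$. The second assertion now follows from (H2), with $Q_*=Q^{\beta_*}$.

By \eqref{o3}, $\ga^2/L^2$ is a slowly varying function of $\la$. Integrating \eqref{o2} gives
\[
T-t=(1+o(1))\frac{\la^2L^2}{2\pi\ga^2}.
\]
Thus $\log\la^2=\log(T-t)-L+O(\log L)$, and \eqref{Lrate} gives the first formula in \eqref{rates}. Finally, by \eqref{o1} and \eqref{o2},
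\[
\frac{d\alpha}{d\log\la^{-2}}=-(1+o(1))\frac L{2\pi}=-\frac{1+o(1)}\pi\sqrt{\log\la^{-2}} .
\]
Integration gives the second formula. \qed

\section{Appendix: the linear lemmas}\label{s7}

\subsection{Local decay}

\begin{proof}[Proof of Lemma~\ref{decay}]
Let $\cR(\tau)=(\cH-\tau)^{-1}$, with $\tau=k^2$, $\Im k>0$ and $0<\Im\tau\le1$. Let $\xi=\cR f$, where $f$ is supported in a fixed disc.

\textbf{Step 1: large $\tau$.} Only large positive $\Re\tau$ needs an argument. The operator $\cH$ is $-D_jD_j$ plus a potential, and both the potential and the curvature of $D$ are supported in $B_1$. Put $\phi=\langle x\rangle$ and $\varpi=\langle x\rangle^{-3/2}$. Pair the equation with $(2\nabla\phi\cdot D+\Delta\phi)\xi$ and take real parts. Since $\nabla^2\phi\ge\varpi^2$ and $|\Delta^2\phi|\lec\varpi^2$, we get
\[
\|\varpi D\xi\|^2\lec\|\varpi\xi\|^2+\|f\|^2+\Im\tau\,\|\xi\|\,\|\xi\|_{H^1},
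\]
where unmarked norms are in $L^2$. We have $\Im\tau\|\xi\|^2\le|\langle f,\xi\rangle_{L^2}|$ and $\|\xi\|_{H^1}\lec|k|\|\xi\|+|\langle f,\xi\rangle_{L^2}|^{1/2}$. So the last term is $O(|k|\|f\|\|\varpi\xi\|)$. Pairing the equation with $\varpi^2\xi$ gives
\[
|k|^2\|\varpi\xi\|^2\lec\|\varpi D\xi\|^2+\|\varpi\xi\|^2+\|f\|^2 .
\]
Together these yield $\|\varpi D\xi\|+|k|\|\varpi\xi\|\lec\|f\|$ for large $|k|$.

\textbf{Step 2: bounded $\tau$.} Let $B$ be a disc of radius $r$, centred at $0$, which contains $\overline{B_1}$ and the support of $f$. We claim that $\|\xi\|_{L^2(B)}\lec|\tau|^{-3}\|f\|$.

The angular Fourier modes of $\xi$ on $\p B$ satisfy $\p_r\xi_l=\Lambda_l(k)\xi_l$, where $\Lambda_l(k)=\p_r\log H^{(1)}_{|l|}(kr)$. We use the following standard properties of Hankel functions. In the closed first quadrant, $\Lambda_l$ is continuous, $\Re\Lambda_l\le0\le\Im\Lambda_l$, and $\Lambda_l(0)=-|l|/r$. Moreover $\Im\Lambda_l\gtrsim_l|k|^{2|l|+1}$ for bounded $k$ with $\arg k\le\pi/4$. On the real axis the inequalities follow from Nicholson's formula and the Wronskian. They extend to the interior because $\Lambda_l$ is holomorphic in $k$.

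If the claim fails, there is a sequence with $\|\xi\|_{L^2(B)}=1$ and $|\tau|^{-3}\|f\|\to0$, along which $k$ and $\beta$ converge. By the spectral theorem, $\arg k\to0$. The real and imaginary parts of Green's formula on $B$ give
\[
\|\xi\|_{H^1(B)}\lec1,\qquad\sum_l\Im\Lambda_l\,|\xi_l|^2\lec\|f\| .
\]
So a subsequence converges to a nonzero solution of $\cH\xi=k^2\xi$ that satisfies the boundary condition, with $k\ge0$.

If $k>0$, all $\xi_l$ vanish, and $\xi=0$ by unique continuation. If $k=0$, then $\xi_l=0$ for $|l|\le2$, and $\xi$ extends to a bounded harmonic function outside $B$. Integration by parts gives $D_{\bar z}\xi=0$. By (R), $\xi=P(z)\p Q^\beta$ with $P$ a polynomial of degree at most two. Since $\p Q^\beta\sim-z^{-2}e_1$, the vanishing of the modes $l=0,-1,-2$ forces $P=0$. Both cases are contradictory, so the claim holds.

\textbf{Step 3: derivatives in $\tau$.} Let $\cR_0$ be the free resolvent and let $\chi$ be any cutoff. Choose a cutoff $\chi_1$ equal to $1$ on $B_1$ and on the support of $\chi$. Then $(1-\chi_1)\cR\chi=\cR_0[\Delta,\chi_1]\cR\chi$. Together with its adjoint, this gives
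\[
\p_\tau(\chi\cR\chi)=\chi\cR\big(1-(1-\chi_1)^2\big)\cR\chi+\chi\cR[\chi_1,\Delta]\,(\p_\tau\cR_0)\,[\Delta,\chi_1]\cR\chi .
\]
Every resolvent on the right stands between cutoffs. By elliptic estimates, each commutator costs a factor $\langle k\rangle$. Induction on $j$ now shows that, for some $A_j$,
\begin{equation}\label{res}
\|\p_\tau^j\chi\cR\chi\|_{L^2\to L^2}\lec\langle\tau\rangle^{-(j+1)/2}(1+|\tau|^{-A_j}).
\end{equation}
Here we use Steps 1 and 2, and the same bounds for $\cR_0$, which are classical.

\textbf{Step 4: time-dependent estimates.} Plancherel's theorem on the line $\Im\tau=1$, with Step 1, bounds the Duhamel operator from $L^2_tL^2_{\rm comp}$ to $L^2_tH^1_{\rm loc}$ on bounded time intervals. Commuting with powers of $\cH$, we get, for $(i\p_t-\cH)w=f$ with $f$ supported in a fixed disc and for $t$ in a bounded interval starting at $0$,
\begin{equation}\label{ls}
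\|w\|_{L^\infty_tH^{2j}}+\|w\|_{L^2_tH^{2j+1}(B_7)}\lec\|w(0)\|_{H^{2j+1}}+\|f\|_{L^2_tH^{2j}} .
\end{equation}

The Fourier--Laplace transform of $\chi e^{-it\cH}\chi$, $t>0$, is $-i\chi\cR\chi$. Take $A\ge9+\max_{j\le4}A_j$ and $l\ge A$. Split $\tau^l\chi\cR\chi$ by a smooth cutoff in $\Re\tau$. By \eqref{res}, the part near zero has four bounded derivatives, and all sufficiently high derivatives of the other part are integrable. These bounds are uniform in $\Im\tau$. Hence
\[
\|\p_t^l\chi e^{-it\cH}\chi\|_{L^2\to L^2}\lec t^{-4},\qquad t\ge1 .
\]
By elliptic regularity the same holds from $L^2$ to $H^1$.

To prove the lemma, split $f$ smoothly into a part supported in $t\ge-3$ and a part supported in $t\le-2$. For the first, differentiate $A$ times in $t$ and use \eqref{ls} with $j=0$. For the second, use the decay just proved.
\end{proof}

\subsection{Approximate Jacobi fields}

\begin{proof}[Proof of Lemma~\ref{static}]
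Let $\chi\in C_c^\infty(B_3)$ equal $1$ on $B_2$. Put $\xi_1=\xi-(1-\chi)r$, and extend it to $\R^2$ by $d+E*f$. Then $\cH\xi_1$ is supported in $B_3$ and has $L^2$ norm $O(\eta)$. Green's formula against a holomorphic section equal to $e_1$ at infinity gives $|c^\parallel|\lec\eta$.

The section $\xi_2=\xi_1-(1-\chi)c\log|x|$ extends to the sphere and has the value $d$ at infinity. Let $S$ be its $L^2$ projection onto the holomorphic sections. By ellipticity of $D_{\bar z}$ on the sphere,
\[
\|\xi_2-S\|_{H^1(\mathbb S^2)}^2\lec4\|D_{\bar z}\xi_2\|_{L^2}^2=\int\langle\cH\xi_2,\xi_2-S\rangle\,dx\lec(|c|+\eta)\|\xi_2-S\|_{L^2(B_3)} .
\]
Since $\xi_2-S$ is harmonic near infinity, this also bounds $d-S(\infty)$. By (R), $S(\infty)\in\C e_1$.
\end{proof}

\subsection{Inversion of the memory operator}

\begin{proof}[Proof of Lemma~\ref{inv}]
The bound on $\dot w$ turns the hypothesis into
\begin{equation}\label{delay}
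w(t)\log\mu+\int_\mu^hw(t-s)\,\frac{ds}s=q(t)+O(M).
\end{equation}
Put $x_0=\log\mu$ and $X=\log h$. For $x\in[x_0,X]$, let $\bar w(x)$ and $\bar q(x)$ be the averages of $w$ and $q$ over $[-e^x,0]$, and let $Y(x)=\int_x^X\bar w$. An integration by parts shows that $Y(x)=\int_{e^x}^hw(-s)\,ds/s+O(M)$.

Average \eqref{delay} over $[-e^x,0]$. For $s\le e^x$, the average of $w(\cdot-s)$ is $\bar w(x)+O(Mse^{-x})$. The integral over $s\ge e^x$ varies by $O(M)$ on this interval. We obtain $x\bar w+Y=\bar q+O(M)$, that is,
\[
\frac d{dx}\frac Yx=-\frac{\bar q+O(M)}{x^2},\qquad Y(X)=0 .
\]
On the other hand, \eqref{delay} at $t=0$ reads $x_0w(0)+Y(x_0)=q(0)+O(M)$. Therefore
\[
w(0)=\frac{q(0)}{x_0}-\int_{x_0}^X\frac{\bar q}{x^2}\,dx+O\Big(\frac M{x_0}\Big)
=\frac{q(0)}X+\int_{x_0}^X\frac{q(0)-\bar q}{x^2}\,dx+O\Big(\frac M{x_0}\Big),
\]
and the lemma follows.
\end{proof}

\end{document}
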